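\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\GL}{GL}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\G}{\mathsf G}
\newcommand{\pe}{\mathsf e}
\newcommand{\pp}{\mathsf p}
\newcommand{\pq}{\mathsf q}
\newcommand{\pr}{\mathsf r}
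\newcommand{\ps}{\mathsf s}
\numberwithin{equation}{section}

\begin{document}

\title[The Brill-Noether function of general nodal curves]{The higher-rank Brill-Noether function of general nodal curves is not computable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Brill-Noether problem for vector bundles on general reducible nodal curves has no numerical solution. No algorithm can approximate to arbitrary precision, from a stable graph and a slope, the supremum of $h^0/\rk$ over the semistable bundles of that slope on a very general, canonically polarized curve with that dual graph. The reason is a universality theorem: the simple finite-dimensional modules of any finitely presented algebra defined over $\Q$ appear as the stable bundles lying over a single point of the Brill-Noether map of such a curve.
\end{abstract}

\maketitle

\section*{Introduction}

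On a general smooth curve, the existence of a line bundle with given degree and number of sections is decided by one inequality (see \cite{GH}). The main problem of higher-rank Brill-Noether theory is to find its replacement for the loci
$$\cB_C(r,d,k)=\{E \text{ stable vector bundle on } C \mid \rk E=r,\ \deg E=d,\ h^0(E)\ge k\}.$$
Since \cite{BGN}, the results are recorded in the \emph{Brill-Noether map}, which plots the points $(d/r,k/r)$ of the non-empty loci. Its upper boundary is given by the \emph{Brill-Noether function}
$$\Phi_C(\mu)=\sup\{h^0(E)/\rk E \mid E \text{ semistable vector bundle of slope }\mu\}.$$
To know $\Phi_C$ is to know the optimal Clifford theorem on $C$ in all ranks. This function also governs stability conditions on coherent systems (see \cite{FN}). We refer to \cite{New} for a survey.
\medskip

For small slopes the answer is numerical. Brambila-Paz, Grzegorczyk and Newstead proved that, on a smooth curve of genus $g\geq2$ and for $0<d<r$, the locus $\cB_C(r,d,k)$ is non-empty exactly when $kg\le r(g-1)+d$. Mercat extended this to slopes less than $2$ in \cite{Mer}, and Bhosle treated irreducible nodal curves in \cite{Bho}. Reducible curves underlie the degeneration method of Teixidor i Bigas \cite{Tei}. Their Brill-Noether loci were studied by Brivio and Favale in \cite{BF}, who found necessary numerical conditions and sufficient ones for bundles of small slope.
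\medskip

In this paper we ask whether such results can be completed to a description of the whole map. We take the most favourable setting: $C$ is a very general stable curve with given dual graph $\G$, whose vertices are labelled by genera, and the polarization is the canonical one. Then $\Phi_C=\Phi_\G$ depends only on $\G$, so the input of the problem is purely combinatorial. The answer is negative, even if one only asks for an approximation.

\begin{theorem*}[Theorem \ref{THM:main}]
There is an algorithm which associates to a Turing machine $M$ a stable graph $\G$ and an integer $\mu>0$ such that, on a very general curve with dual graph $\G$:
\begin{enumerate}[(a)]
\item if $M$ halts, there is a stable vector bundle $E$ of slope $\mu$ with $h^0(E)=3\rk E$;
\item if $M$ does not halt, there is $\varepsilon>0$ such that $h^0(E)\le(3-\varepsilon)\rk E$ for all semistable vector bundles $E$ of slope at most $\mu+\varepsilon$.
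\end{enumerate}
\end{theorem*}

Thus $\Phi_\G(\mu)$ cannot be computed to arbitrary precision, and no effective list of Clifford-type inequalities is complete (see Corollary \ref{COR:main}). The geometric part of the proof describes, in all ranks at once, the bundles lying over the point $(\mu,3)$.

\begin{theorem*}[Theorem \ref{THM:univ} and Corollary \ref{COR:univ}]
From a finitely presented associative $\Q$-algebra $A$ one can compute a stable graph $\G$ and an integer $\mu>0$ with the following property. On a very general curve $C$ with dual graph $\G$, the locus $\cB_C(r,\mu r,3r)$ is empty unless $4$ divides $r$, and in that case it is in bijection with the isomorphism classes of simple $A\otimes\C$-modules of dimension $r/4$.
\end{theorem*}

Our curves have rational components, and we count locally free sheaves only. In both respects the setting differs from that of \cite{BF}. We do not settle the corresponding problem for general smooth curves.
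\medskip

The encoding of equations by collinearities is due to von Staudt and is the basis of Mn\"ev's theorem \cite{Mn}. Cartwright \cite{Car} and Len \cite{Len} used it for divisors of rank two on graphs. K\"uhne and Yashfe \cite{KY1,KY2} used its matrix version to prove undecidability results for exact and approximate representations of matroids. There the dimensions of all subspaces are prescribed, while a Brill-Noether locus prescribes only three numbers. Our main geometric point, Proposition \ref{PROP:rigid}, is that semistability forces all the others, with error bounds that are uniform in the rank.

The undecidability input is the recent theorem $\mathrm{LIN\text{-}MIP}^*=\mathrm{RE}$ of \cite{LIN}, which refines \cite{MIP}. It concerns unitary matrices and the Hilbert-Schmidt norm, whereas vector bundles produce arbitrary matrices and errors of small rank. These two kinds of approximation also meet in the construction of non-linear-sofic groups in \cite{NLS}, and we do not claim the idea of passing from one to the other. We prove the statement we need in Section \ref{SEC:unit}, by combining a trace inequality with the method of angles of \cite{DJ} and \cite{EJ}.

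\section{Notations and preliminary results}

\subsection{Nodal curves and stability}
We work over $\C$. Let $C$ be a stable curve with smooth components. A component $X$ has genus $g_X$, contains $\delta_X$ nodes and has weight $w_X=(2g_X-2+\delta_X)/(2p_a(C)-2)$. For a depth one sheaf $F$ of rank $r_X$ on $X$ we set
$$\rk_wF=\sum_X w_Xr_X,\qquad \deg_wF=\chi(F)-\chi(\cO_C)\rk_wF.$$
Stability is defined by the slope $\deg_w/\rk_w$ (see \cite{Ses,BF}). For vector bundles, these are the usual rank and total degree. For a subcurve $Y$ we have $\deg_w\cO_Y=\frac12\#(Y\cap Y^c)$.

Let $E$ be a vector bundle and choose subbundles $F_X\subseteq E|_X$ of ranks $r_X$. The local sections of $E$ which lie in $F_X$ on every $X$ form a subsheaf $F$. It is the kernel of the surjection $\bigoplus_X F_X\to\bigoplus_p(F_X|_p+F_{X'}|_p)$, where $p\in X\cap X'$ runs over the nodes. Hence
\begin{equation}\label{EQ:deg}
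\deg_wF=\sum_X\deg F_X+\sum_p\Big(\frac{r_X+r_{X'}}2-\dim(F_X|_p+F_{X'}|_p)\Big).
\end{equation}
Every subsheaf of $E$ has finite colength in a subsheaf of this form.

The curves with dual graph $\G$ form an irreducible family. Those carrying a semistable bundle with given rank, degree and number of sections form a constructible subset. So $\Phi_C$ is the same function $\Phi_\G$ for all very general $C$.

\begin{lemma}\label{LEM:FL}
Let $1\le \mu\le g-1$ and let $X$ be a very general smooth curve of genus $g$. If the Harder-Narasimhan slopes of a bundle $G$ on $X$ lie in $[0,\mu]$, then
$$h^0(G)\le\rk G+\frac{\mu+1}{g}\deg G.$$
\end{lemma}

\begin{proof}
We can assume $G$ semistable, of rank $r$ and degree $d$. If $d<r$, then $G(-p)$ has no sections, so $h^0(G)\le r$. For $r\le d\le r(g-1)$, \cite[Theorem 1.1]{FL} gives
$$h^0(G)<r+\frac{g\,d^2}{4r(g-1)^2}+\frac rg$$
on a smooth curve generating the Picard group of a K3 surface. For each $(r,d)$ this is an open condition on the curve, by semistable reduction and semicontinuity. So it holds on $X$. The right-hand side is at most $r+\mu d/g+d/g$.
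\end{proof}

\subsection{Algebras and asymptotic representations}
All algebras and homomorphisms are unital. For a sequence $(n_j)$ of positive integers, let $\cR$ be the quotient of $\prod_jM_{n_j}(\C)$ by the ideal of sequences of rank $o(n_j)$. Its units are the classes of sequences of invertible matrices. An \emph{asymptotic representation} of a $\C$-algebra is a homomorphism to such a ring $\cR$. We will often drop the index $j$.

An \emph{elementary presentation} consists of a finite set $S$ of symbols, containing the symbol $1$, and of relations of the form $xy=z$ or $x+y=z$ with $x,y,z\in S$. It defines the $\C$-algebra generated by the symbols \emph{and their inverses}, subject to these relations, with $1$ as the unit. We always include the relations $x1=x$ and $1x=x$.

By adding symbols, one can impose any equality of words in the symbols and their inverses. One can also add a symbol for any non-zero rational number, starting from $1+1=2$ and $2+(-1)=1$.

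\begin{lemma}\label{LEM:morita}
From a finitely presented $\Q$-algebra $A$ one can compute an elementary presentation of $M_4(A\otimes\C)$.
\end{lemma}

\begin{proof}
Present $M_4(\C)$ by two mutually commuting pairs of anticommuting involutions with rational entries. We can add a symbol for any $D\in\GL_4(\Q)$. Indeed, $D$ is a sum of rational multiples of words in these involutions. We add these terms one at a time to a large integer $c$, so that all partial sums are invertible, and impose that the result is $D+c$.

After adding generators, $A$ is presented by generators $a$, among which are $0$ and $1$, and relations $a+b=c$ and $ab=c$. Add a symbol $X_a$ for each generator, with the relation $DX_aD^{-1}+1=2X_a$, where $D=\diag(2,1,3,5)$. In a matrix algebra $M_4(B)$ this says exactly that $X_a$ is an elementary matrix $e_{12}(b_a)$ with $b_a\in B$. Impose $X_0=1$ and $X_1=e_{12}(1)$. Finally, express the relations of $A$ by
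$$e_{12}(b)e_{12}(b')=e_{12}(b+b'),\qquad [e_{12}(b),e_{23}(b')]=e_{13}(bb'),$$
conjugating by permutation matrices to pass from $e_{12}$ to $e_{23}$ and $e_{13}$.
\end{proof}

\section{Nodal curves associated to an algebra}\label{SEC:curve}

In this section and the next, $A$ is a $\C$-algebra with a fixed elementary presentation.

\subsection{The configuration}
Let $I$ be the set consisting of $\pe_1,\pe_2,\pe_3$, of three elements $\pp_x,\pq_x,\pr_x$ for each $x\in S$, and of one element $\ps$ for each additive relation. The \emph{triples of the first kind} are
$$(\pe_1,\pe_2,\pp_x),\qquad(\pe_2,\pe_3,\pq_x),\qquad(\pe_1,\pe_3,\pr_x)\qquad(x\in S).$$
The \emph{triples of the second kind} are $(\pp_x,\pq_y,\pr_z)$ for each relation $xy=z$, and
$$(\pp_x,\pe_3,\ps),\qquad(\pr_y,\pe_2,\ps),\qquad(\pp_z,\pq_1,\ps)$$
for each relation $x+y=z$, where $\ps$ is the corresponding element.

Let $R$ be a $\C$-algebra. A \emph{realization} over $R$ is a family of rows $v_i\in R^3$, $i\in I$, such that $v_{\pe_1},v_{\pe_2},v_{\pe_3}$ is the standard basis and $v_c\in R^\times v_a+R^\times v_b$ for each triple $(a,b,c)$. A homomorphism $A\to R$ gives the realization
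\begin{equation}\label{EQ:model}
v_{\pp_x}=(1,x,0),\quad v_{\pq_x}=(0,1,x),\quad v_{\pr_x}=(1,0,-x),\quad v_{\ps}=(1,x,-y).
\end{equation}
Here $v_c=v_a+\beta v_b$ for each triple, and for the seven types above, in the order listed,
\begin{equation}\label{EQ:beta}
\beta=x,\ \ x,\ \ -x,\ \ -x,\ \ -y,\ \ x,\ \ -y.
\end{equation}

\begin{lemma}\label{LEM:staudt}
Any realization over $R$ can be brought to the form \eqref{EQ:model}, for some homomorphism $A\to R$, by multiplying each $v_i$ on the left by a unit and all of them on the right by one invertible diagonal matrix.
\end{lemma}

\begin{proof}
By the triples of the first kind, we can assume $v_{\pp_x}=(1,P_x,0)$, $v_{\pq_x}=(0,1,Q_x)$ and $v_{\pr_x}=(1,0,-R_x)$, where $P_x,Q_x,R_x$ are units. Multiplying by $\diag(1,P_1^{-1},(P_1Q_1)^{-1})$ and rescaling, we get $P_1=Q_1=1$. A relation $xy=z$ gives $P_xQ_y=R_z$. In particular $P_x=Q_x=R_x$. For a relation $x+y=z$, the first two triples give $v_\ps=(1,P_x,-P_y)$ up to a unit, and the third gives $P_x=P_z-P_y$.
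\end{proof}

\subsection{The curve}
Let $N$ be the number of triples of the second kind and set $\nu=72N$. Let $T$ be the list which contains each triple of the first kind $\nu$ times and each triple of the second kind once. We set
$$\mu=\#T.$$
Let $\delta_i\le\mu$ be the number of members of $T$ containing $i\in I$. The curve $C$ has:
\begin{itemize}
\item a component $C_i$ of genus $g_i=1+18\mu^2\delta_i$ for each $i\in I$;
\item a rational component $L_t$ for each $t=(a,b,c)\in T$, meeting each of $C_a,C_b,C_c$ in one node.
\end{itemize}
There are no other nodes. This is a connected stable curve, and we call $\G$ its dual graph. The only generality assumption we make is that each $C_i$ satisfies the conclusion of Lemma \ref{LEM:FL}.

Put $h=36\mu^2+1$. Then $\omega_C$ has degree $h\delta_i$ on $C_i$ and $1$ on $L_t$, so its total degree is $(3h+1)\mu$. Therefore
\begin{equation}\label{EQ:weights}
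\mu w_{C_i}=\tau\delta_i,\qquad \mu w_{L_t}=1-3\tau,\qquad\text{where}\quad \frac14\le\tau=\frac h{3h+1}<\frac13 .
\end{equation}
From now on we use the indices $i$ and $t$ for objects attached to $C_i$ and $L_t$.

\subsection{Standard bundles}
We call a vector bundle of rank $n$ \emph{standard} if it is trivial on each $C_i$ and isomorphic to $\cO(1)^{n}$ on each $L_t$. It has slope $\mu$.

Trivialize $\cO_{L_t}(1)$ at the three nodes so that the value of any section at the third is the sum of its values at the first two. A standard bundle is then given by matrices $\alpha_t,\beta_t\in\GL_n(\C)$: the fibres on $C_a,C_b,C_c$ are glued to those on $L_t$ by $\alpha_t,\beta_t,1$. We have
\begin{equation}\label{EQ:sections}
H^0(E)=\{(u_i)\in(\C^n)^I\mid u_c=\alpha_tu_a+\beta_tu_b\ \text{ for all }t=(a,b,c)\in T\}.
\end{equation}
For a finite-dimensional $A$-module $U$, let $E_U$ be the standard bundle with $\alpha_t=1$ and $\beta_t$ given by \eqref{EQ:beta}.

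\begin{proposition}\label{PROP:standard}
\hfill
\begin{enumerate}[(a)]
\item A standard bundle $E$ is semistable, and $h^0(E)\le3\rk E$.
\item Equality holds if and only if $E\simeq E_U$ for an $A$-module $U$, which is unique up to isomorphism.
\item $E_U$ is stable if and only if $U$ is simple.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $F\subseteq E$ be as in \eqref{EQ:deg}. We have $\deg F_i\le0$ and $\deg F_t\le r_t$, and the node $C_i\cap L_t$ contributes at most $-\frac12|r_t-r_i|$. By \eqref{EQ:weights},
\begin{equation}\label{EQ:ss}
\deg_wF-\mu\rk_wF\le\sum_{t}\sum_{i\in t}\Big(\tau(r_t-r_i)-\frac12|r_t-r_i|\Big)\le0.
\end{equation}
So $E$ is semistable. By \eqref{EQ:sections}, a section is determined by $u=(u_{\pe_1},u_{\pe_2},u_{\pe_3})$.

(b) If $h^0(E)=3n$, then $u$ is arbitrary and $u_i=v_iu$ for a realization $(v_i)$ over $M_n(\C)$. By Lemma \ref{LEM:staudt}, after changing the trivializations on the $C_i$, it has the form \eqref{EQ:model}. These rows determine $\alpha_t$ and $\beta_t$, so $E\simeq E_U$. Conversely, \eqref{EQ:model} gives $3n$ sections of $E_U$.

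An isomorphism $E_U\to E_{U'}$ is a constant map $f_i$ on each $C_i$, with $f_c=f_a$ and $f_c\beta_t=\beta'_tf_b$. Since $\beta_t=1$ for the triples of the first kind ending in $\pp_1$ and $\pq_1$, all the $f_i$ coincide. Their common value is $A$-linear.

(c) By \eqref{EQ:ss}, a non-zero $F$ has slope $\mu$ exactly when all its ranks agree, $F_i=U_i\otimes\cO$, $F_t=U_t\otimes\cO(1)$, and the fibres match at the nodes. As in (b), this means that the $U_i$ are one and the same submodule of $U$.
\end{proof}

\section{Brill-Noether loci with three sections per unit rank}

We now show that a semistable bundle whose invariants are close to those of the bundles $E_U$ gives an approximate realization. In the following statement, the implied constants depend only on $\mu$.

\begin{proposition}\label{PROP:rigid}
Let $E$ be a semistable vector bundle on $C$ of rank $n$ and slope at most $\mu+\eta$, where $0\le\eta\le1/6$. Let $V\subseteq H^0(E)$ have dimension $k\le3n$, and set $\Delta=\eta n+3n-k$.
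\begin{enumerate}[(a)]
\item If $\Delta=0$, then $E$ is standard.
\item There are linear maps $u_i\colon V\to\C^n$, $i\in I$, with the following properties. The map $(u_{\pe_1},u_{\pe_2},u_{\pe_3})$ has rank $3n+O(\Delta)$. For each triple $(a,b,c)$, the maps $(u_a,u_b)$, $(u_a,u_c)$, $(u_b,u_c)$ and $(u_a,u_b,u_c)$ have rank $2n+O(\Delta)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a component $X$, let $G_X\subseteq E|_X$ be the subsheaf generated by $V$. Write $d_X\geq 0$ for its degree and $n-l_X$ for its rank. Let $W_X\subseteq V^*$ be the annihilator of the sections vanishing on $X$, so that $\dim W_X\le h^0(G_X)$.

Let $P_{ti}\subseteq W_t\cap W_i$ be the annihilator of the sections vanishing at the node $L_t\cap C_i$, and write $\dim P_{ti}=n-m_{ti}$. Then $m_{ti}\ge l_t$ and $m_{ti}\ge l_i$. For $t=(a,b,c)$ we define the non-negative integers
\begin{gather*}
\zeta_t=h^0(G_t)-\dim(P_{ta}+P_{tb}),\qquad D_t=\zeta_t+m_{ta}+m_{tb}+m_{tc},\\
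\epsilon_t=\dim(W_a\cap W_b)+l_a+l_b.
\end{gather*}
Finally, we set $D=\sum_{i\in I}d_i$, $D'=\sum_{t\in T}D_t$ and $\kappa=D/(9\mu)$. Our aim is to show that all of $D$, $D'$ and $\epsilon_t$ are $O(\Delta)$.
\medskip

{\bf Step (A)} \emph{We have $\dim W_i\le n-l_i+\kappa$ for all $i\in I$.}

Apply \eqref{EQ:deg} to a subbundle of $E|_{C_i}$, taking zero on the other components. By semistability, its slope is at most $\delta_i/2+\tau\delta_i+\eta\le\delta_i\le\mu$. As $G_i$ is globally generated, its Harder-Narasimhan slopes lie in $[0,\mu]$. We conclude by Lemma \ref{LEM:FL}, since $(\mu+1)/g_i\le1/(9\mu)$.
\medskip

{\bf Step (B)} \emph{We have $W_{\pe_1}+W_{\pe_2}+W_{\pe_3}=V^*$.}

Otherwise a non-zero section vanishes on $C_{\pe_1},C_{\pe_2},C_{\pe_3}$. It generates a subsheaf $\cO_Y$, where $Y$ is its support, and so
\begin{equation}\label{EQ:Y}
\tfrac12\#(Y\cap Y^c)-\mu\rk_w\cO_Y\le\eta\le\tfrac16 .
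\end{equation}
By \eqref{EQ:weights} the left-hand side is a sum over $T$. The term of $t$ consists of $\frac12$ for each point of $Y\cap Y^c$ on $L_t$, of $-\tau$ for each $i\in t$ with $C_i\subseteq Y$, and of $3\tau-1$ if $L_t\subseteq Y$. Every term is at least $-1$. If $Y$ contains at most one $C_i$ with $i\in t$, the term is non-negative, and it exceeds $\frac16$ as soon as $Y$ meets $L_t$.

In particular the terms of the first kind are non-negative. If $Y$ contains one of the components indexed by $\pp_x,\pq_x,\pr_x$, the sum exceeds $\nu/6-N>\frac16$. If it contains none, all terms are non-negative and one of them exceeds $\frac16$. Both cases contradict \eqref{EQ:Y}.
\medskip

{\bf Step (C)} \emph{Let $i,j,j'$ be the members of $t$, in any order. Then}
\begin{equation}\label{EQ:two}
\dim\frac{W_t}{P_{ti}+P_{tj}}\le D_t,\qquad \dim\frac{W_i+W_j+W_{j'}}{W_i+W_j}\le2D_t+\kappa .
\end{equation}

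Since $G_t$ is a sum of line bundles on $\mathbb P^1$, the number $h^0(G_t(-p-p'))$ does not depend on the points $p,p'$. Taking the nodes on $C_a$ and $C_b$, we see that it is at most $\zeta_t$. At the node $p$ on $C_i$, the kernel of $G_t|_p\to E|_p$ has dimension at most $m_{ti}$. So the sections of $G_t$ which vanish, as sections of $E|_{L_t}$, at the nodes on $C_i$ and $C_j$ form a space of dimension at most $\zeta_t+m_{ti}+m_{tj}$. This gives the first inequality. The second follows, because $P_{tj'}\subseteq W_t$ has codimension at most $m_{tj'}+\kappa$ in $W_{j'}$.
\medskip

{\bf Step (D)} \emph{We have $\epsilon_t\le\Delta+3\kappa$ if $t$ is of the first kind, and $\epsilon_t\le\Delta+5\kappa+2D'/\nu$ if it is of the second kind.}

For any $e\in I$, Step (A) gives $\dim(W_a+W_b+W_e)\le3n+3\kappa-\epsilon_t$. Hence
$$\epsilon_t\le\Delta+3\kappa+\codim(W_a+W_b+W_e).$$
For the first kind, we take for $e$ the remaining $\pe_j$ and use Step (B).

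For the second kind, $(a,b)$ has the form $(\pp_x,\pq_y)$, $(\pp_x,\pe_3)$ or $(\pr_y,\pe_2)$. We take $e=\pe_2,\pe_1,\pe_1$ respectively. At most two of the $\pe_j$ are missing from $\{a,b,e\}$, and each of them forms a triple of the first kind with two members of this set. For each such triple, choose among its $\nu$ copies $t'$ one with the least $D_{t'}$. These numbers add up to at most $D'/\nu$. By Step (B) and \eqref{EQ:two}, the codimension is at most $2D'/\nu+2\kappa$.
\medskip

{\bf Step (E)} \emph{We have $\eta n\ge D+\frac1{12}D'-\frac32\sum_t\epsilon_t$.}

Let $F_X$ be the saturation of $G_X$ in $E|_X$, and let $F\subseteq E$ be the corresponding subsheaf. Consider the node $p=L_t\cap C_i$. The image of $V$ in $E|_p$ has dimension $n-m_{ti}$ and lies in both $F_t|_p$ and $F_i|_p$. So the lengths of $F_t/G_t$ and $F_i/G_i$ at $p$ are at least $m_{ti}-l_t$ and $m_{ti}-l_i$. Moreover, $F_t|_p+F_i|_p$ has codimension at least $\max(0,l_t+l_i-m_{ti})$ in $E|_p$. By \eqref{EQ:deg},
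$$\deg_wF\ge D+\sum_t\Big(d_t+\sum_{i\in t}\max\big\{2m_{ti}-\tfrac32(l_t+l_i),\ m_{ti}-\tfrac12(l_t+l_i)\big\}\Big).$$
We use the first entry of the maximum for $i=a,b$ and the second for $i=c$.

As $G_t$ is globally generated on $\mathbb P^1$, we have $h^0(G_t)=d_t+n-l_t$. Therefore
\begin{equation}\label{EQ:dt}
d_t=\zeta_t+\dim(P_{ta}+P_{tb})-n+l_t\ \ge\ n+\zeta_t+l_t-m_{ta}-m_{tb}-\dim(W_a\cap W_b).
\end{equation}
On the other hand, semistability and \eqref{EQ:weights} give
$$\deg_wF\le\eta n+\mu\rk_wF\le\eta n+\sum_t\big(n-\tfrac14l_c\big).$$
Putting these together we obtain
$$\eta n\ge D+\sum_t\Big(\zeta_t+(m_{ta}-l_t)+(m_{tb}-l_t)+\big(m_{tc}-\tfrac12l_t-\tfrac14l_c\big)-\tfrac32\epsilon_t\Big).$$
The first three summands are non-negative and the fourth is at least $m_{tc}/4$. Since $D_t\le\zeta_t+(m_{ta}-l_t)+(m_{tb}-l_t)+3m_{tc}$, these four add up to at least $D_t/12$.
\medskip

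We can now conclude. By Step (D),
$$\tfrac32\sum_t\epsilon_t\le\tfrac32\mu\Delta+\tfrac{15}2\mu\kappa+\frac{3N}\nu D'=\tfrac32\mu\Delta+\tfrac56D+\tfrac1{24}D'.$$
Then Step (E) gives $\frac16D+\frac1{24}D'\le(1+\frac32\mu)\Delta$. So all of $d_i,\kappa,\zeta_t,m_{ti},l_X,\epsilon_t$ are $O(\Delta)$.

If $\Delta=0$, they all vanish. Then each $G_X$ has rank $n$, each $G_i$ is trivial, and $d_t=n$ by \eqref{EQ:dt}. Since $\deg E\le\mu n=\sum_X d_X$, we get $G_X=E|_X$ for all $X$. The sections of $E|_{L_t}$ surject onto the sum of two fibres, so all its summands have positive degree and $E|_{L_t}\simeq\cO(1)^n$. This proves (a).

For (b), let $u_i$ be the evaluation at any one node on $C_i$. All the subspaces $P_{ti}$ have codimension $O(\Delta)$ in $W_i$, and $\dim W_t=2n+O(\Delta)$. The assertions follow from Steps (B) and (C).
\end{proof}

\begin{theorem}\label{THM:univ}
Let $A$, $C$ and $\mu$ be as in Section \ref{SEC:curve}.
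\begin{enumerate}[(a)]
\item We have $\Phi_C(\mu)\le3$. For each $n$, the map $U\mapsto E_U$ is a bijection from the isomorphism classes of simple $A$-modules of dimension $n$ onto $\cB_C(n,\mu n,3n)$.
\item If $A$ has an asymptotic representation, then $\Phi_C(\mu)=3$.
\item If $A$ has none, there is $\varepsilon>0$ such that $h^0(E)\le(3-\varepsilon)\rk E$ for all semistable vector bundles of slope at most $\mu+\varepsilon$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) follows from Propositions \ref{PROP:rigid}(a) and \ref{PROP:standard}.

(b) Lift the symbols to invertible matrices, and form the standard bundle $E$ with $\alpha_t=1$ and $\beta_t$ as in \eqref{EQ:beta}. It is semistable. The rows \eqref{EQ:model} satisfy $v_c=v_a+\beta_tv_b$ up to rank $o(n)$, so $h^0(E)\ge3n-o(n)$ by \eqref{EQ:sections}.

(c) If there is no such $\varepsilon$, Proposition \ref{PROP:rigid} applies to a sequence of pairs $(E,V)$ with $\Delta=o(n)$. Choose $\sigma\colon\C^{3n}\to V$ inverse to $(u_{\pe_1},u_{\pe_2},u_{\pe_3})$ up to rank $o(n)$, and put $v_i=u_i\sigma\in M_n(\C)^3$. For a triple $(a,b,c)$, the ranks of $(v_a,v_b)$ and $(v_a,v_b,v_c)$ differ by $o(n)$. So $v_c=\alpha v_a+\beta v_b$ up to rank $o(n)$, for some matrices $\alpha,\beta$. As $(v_b,v_c)$ and $(v_a,v_c)$ have rank $2n-o(n)$, both $\alpha$ and $\beta$ have corank $o(n)$. Hence $(v_i)$ is a realization over $\cR$, and Lemma \ref{LEM:staudt} gives a homomorphism $A\to\cR$.
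\end{proof}

Lemma \ref{LEM:morita} and Morita equivalence now give the following.

\begin{corollary}\label{COR:univ}
From a finitely presented $\Q$-algebra $A$ one can compute $\G$ and $\mu$ such that, on a very general curve $C$ with dual graph $\G$, the locus $\cB_C(r,\mu r,3r)$ is in bijection with the isomorphism classes of simple $A\otimes\C$-modules of dimension $r/4$. In particular it is empty unless $4$ divides $r$.
\end{corollary}

\begin{example}
The Weyl algebra has no non-zero finite-dimensional module. Its action on polynomials, truncated in degree $n$, is an asymptotic representation. On the corresponding curves $\Phi_C(\mu)=3$, and no bundle attains this value.
\end{example}

\begin{example}
Let $f\in\mathbb Z[y_1,\dots,y_m]$. Let $A$ be the quotient of $U(\mathfrak{sl}_2^{\oplus m})[y_1,\dots,y_m]$ by $f$ and by the elements $\Omega_i-y_i^2$. Here $\Omega_i$ is the Casimir element of the $i$-th factor, normalized to act by $s^2$ on the simple module of dimension $s$. Then $A\otimes\C$ has a simple finite-dimensional module if and only if $f$ has a zero in non-zero integers. By \cite{Mat}, no algorithm decides from $(\G,\mu)$ whether $(\mu,3)$ belongs to the Brill-Noether map. This does not use the next section, but it says nothing about approximating $\Phi_\G$.
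\end{example}

\section{Uncomputability of the Brill-Noether function}\label{SEC:unit}

By Theorem \ref{THM:univ}, it remains to construct algebras which have a finite-dimensional module if a given machine halts, and no asymptotic representation otherwise.

Write $\|X\|^2=\tr X^*X$. For a sequence $(n_j)$, let $\cU$ be the quotient of $\prod_jU(n_j)$ by the subgroup of sequences with $\|u_j-1\|^2=o(n_j)$. We use the following result.

\begin{theorem}[\cite{LIN}]\label{THM:LIN}
From a Turing machine $M$ one can compute a finitely presented group $\Gamma$, with generators $x_1=J,x_2,\dots,x_\ell$ satisfying $x_m^2=1$, such that:
\begin{enumerate}[(a)]
\item if $M$ halts, $J$ is non-trivial in some finite quotient of $\Gamma$;
\item if $M$ does not halt, $J$ is killed by every homomorphism from $\Gamma$ to a group $\cU$.
\end{enumerate}
\end{theorem}

This is the group-theoretic form of $\mathrm{LIN\text{-}MIP}^*=\mathrm{RE}$. That theorem produces a binary linear system game which has a perfect finite-dimensional strategy if $M$ halts, and has quantum value less than $1$ otherwise. The group $\Gamma$ is its solution group. One gets (a) from \cite{CM} and the residual finiteness of finitely generated linear groups, and (b) from \cite{Slo}.

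\subsection{A trace inequality}
Let $h_1,h_2,h_3$ be positive definite Hermitian matrices of size $n$, viewed as inner products, and set
$$A_{ij}=(h_i+h_j)^{-1}(h_i-h_j)=-A_{ji}.$$
This operator is self-adjoint for both $h_i$ and $h_j$, with spectrum in $(-1,1)$. Below, $\{i,j,k\}=\{1,2,3\}$, and we put
$$\Theta=\sum_{i<j}\tr A_{ij}^2,\qquad \Xi=\sum_{i=1}^3\tr(A_{ij}A_{ik}).$$

\begin{lemma}\label{LEM:trace}
We have $\Xi\ge\Theta/5$.
\end{lemma}

\begin{proof}
Fix $i$, choose a basis in which $h_i=1$, and write $a=A_{ij}$, $b=A_{ik}$. Then $(\frac12+h_j)^{-1}=2(1+a)(3-a)^{-1}$. This is at most $\varphi(a)$, where $\varphi(x)=\frac19(6+8x+3x^2+x^3)$, because
$$(3-x)\varphi(x)-2(1+x)=\tfrac19x^2(1-x^2).$$
For positive definite $B,B'$ and self-adjoint $Z$ we have $(B+B')^{-1}\le ZB^{-1}Z+(1-Z)B'^{-1}(1-Z)$. Indeed, $\langle(B+B')^{-1}v,v\rangle$ is the minimum of $\langle B^{-1}v_1,v_1\rangle+\langle B'^{-1}v_2,v_2\rangle$ over $v_1+v_2=v$. Taking $Z=\frac12-\frac14(a-b)$, we get
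$$\tr\big((h_1+h_2+h_3)^{-1}h_i\big)\le\tr\big(Z^2\varphi(a)\big)+\tr\big((1-Z)^2\varphi(b)\big).$$
By cyclicity, the right-hand side involves only traces of the form $\tr(a^pb^q)$. These are the moments of a positive measure $m_i$ of mass $n$ on $[-1,1]^2$: the mass of $(x,y)$ is $\tr(\Pi_x\Pi'_y)$, where $\Pi_x,\Pi'_y$ are the spectral projectors of $a,b$. So the right-hand side equals $\int f\,dm_i$ where, with $s=x+y$, $d=x-y$ and $c=x^3+y^3$,
\begin{align*}
f&=\Big(\frac12-\frac d4\Big)^2\varphi(x)+\Big(\frac12+\frac d4\Big)^2\varphi(y)\\
&=\frac13+\frac{2s}9+\frac c{36}+\frac{s^2}{24}-\frac{d^2}{288}\big(28-d^2+8s+3s^2-2c\big).
\end{align*}
We have $d^2\le4$ and $c=s(x^2-xy+y^2)$, with the last factor in $[0,3]$. If $s\ge0$, then $8s-2c\ge0$. If $s\le0$, then $c\le0$ and $8s+3s^2\ge-16/3$. So the bracket is at least $18$, and
$$f\le\frac13+\frac{2s}9+\frac c{36}+\frac{s^2}{24}-\frac{d^2}{16}.$$
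Now integrate and sum over $i$. The traces on the left add up to $n$. The terms in $s$ and $c$ cancel, because $A_{ji}=-A_{ij}$. What remains is $0\le\frac1{24}(2\Theta+2\Xi)-\frac1{16}(2\Theta-2\Xi)$, that is, $\Theta\le5\Xi$.
\end{proof}

\subsection{From small rank to small norm}
Let $\F$ be the field with $29$ elements. Let $R$ be the group algebra over $\F$ of the free product of $\ell$ groups of order two, with generators $x_1,\dots,x_\ell$, and let $W\subset R$ be the span of $1,x_1,\dots,x_\ell$. Following \cite{EJ}, consider the subgroups
$$H_1=e_{12}(\F),\qquad H_2=e_{23}(\F),\qquad H_3=e_{31}(W)$$
of $\GL_3(R)$. Each $K_i=\langle H_j,H_k\rangle$ is a finite $29$-group in which commutators are central. Let $\Lambda_0$ be the quotient of $K_1*K_2*K_3$ which identifies the two copies of each $H_k$. It is finitely presented and maps to $\GL_3(R)$.

\begin{lemma}\label{LEM:angle}
In a finite-dimensional unitary representation of $K_i$ without invariant vectors, let $\xi$ be fixed by $H_j$ and $\xi'$ by $H_k$. Then $|\langle\xi,\xi'\rangle|\le29^{-1/2}\|\xi\|\,\|\xi'\|$.
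\end{lemma}

\begin{proof}
By the Cauchy-Schwarz inequality we can assume the representation irreducible. If it is a non-trivial character, one of the two vectors is zero. Otherwise, by symmetry, let $H_j=\langle g\rangle$ have order $29$. Some $g'\in H_k$ has a commutator with $g$ which acts as a primitive $29$-th root of unity. So $g'$ permutes the $29$ eigenspaces of $g$ cyclically, and the components of $\xi'$ in them have equal norms.
\end{proof}

\begin{proposition}\label{PROP:unit}
For any homomorphism $\rho\colon\Lambda_0\to\cR^\times$ there is a homomorphism $\pi\colon\Lambda_0\to\cU$ with $\ker\rho\subseteq\ker\pi$, such that $\pi(\gamma)\ne1$ whenever $\rho(\gamma)$ is an involution conjugate to $-\rho(\gamma)$ in $\cR$.
\end{proposition}

\begin{proof}
First we lift $\rho|_{K_i}$ to true representations $\rho_i$ on $\C^n$. Choose any lifts $\tilde\rho(g)$, $g\in K_i$, with $\tilde\rho(1)=1$. The vectors $v$ such that $\tilde\rho(g)\tilde\rho(g')v=\tilde\rho(gg')v$ for all $g,g'$ form an invariant subspace of codimension $o(n)$. We let $K_i$ act trivially on a complement.

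On the triples of inner products $(h_1,h_2,h_3)$ with $h_i$ invariant under $\rho_i$, consider the non-negative function
$$\sum_{i<j}\big(2\log\det(h_i+h_j)-\log\det h_i-\log\det h_j\big).$$
Let $Z$ be $h_i$-self-adjoint and commute with $\rho_i$. The derivative along $h_ie^{sZ}$ at $s=0$ is $\tr((A_{ij}+A_{ik})Z)$. So, for the complete Riemannian metric $\tr Z^2$, the $i$-th component of the gradient is $\bar A_{ij}+\bar A_{ik}$, where the bar denotes the average under conjugation by $\rho_i(K_i)$. A smooth function bounded below on a complete manifold has points with arbitrarily small gradient. We fix a triple with $\|\bar A_{ij}+\bar A_{ik}\|\le1$ for all $i$, the norm being taken with respect to $h_i$. Then $\tr(\bar A_{ij}\bar A_{ik})\le\frac14$.

For $g\in H_k$, the matrices $\rho_i(g)$ and $\rho_j(g)$ agree up to rank $o(n)$. So $\rho_i(g)$ preserves $h_j$ up to rank $o(n)$. It follows that $\rho_i(g)^{-1}A_{ij}\rho_i(g)-A_{ij}$ has rank $o(n)$, and its operator norm for $h_i$ is at most $2$. Hence $A_{ij}$ is at distance $o(\sqrt n)$ from its $H_k$-average. Likewise, $A_{ik}$ is at distance $o(\sqrt n)$ from its $H_j$-average. Lemma \ref{LEM:angle}, applied to the action of $K_i$ on matrices by conjugation, gives
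$$\tr(A_{ij}A_{ik})\le\tr(\bar A_{ij}\bar A_{ik})+29^{-1/2}\|A_{ij}\|\,\|A_{ik}\|+o(n).$$
We may suppose $n\to\infty$, after replacing each matrix by a direct sum of copies of itself. Summing over $i$, we get $\Xi\le29^{-1/2}\Theta+o(n)$. Since $29>25$, Lemma \ref{LEM:trace} gives $\Theta=o(n)$.

From now on we use the inner product $h_1$. As $\Theta=o(n)$, all but $o(n)$ eigenvalues of the positive operator $B_j=(h_1^{-1}h_j)^{1/2}$ are $1+o(1)$. So $B_j$ agrees up to rank $o(n)$ with an operator tending to $1$ in operator norm. Moreover, $B_j\rho_j(g)B_j^{-1}$ is unitary for $g\in K_j$. Therefore $\rho(\gamma)$ has a representative $u_\gamma+e_\gamma$, with $u_\gamma$ unitary and $e_\gamma\to0$ in operator norm. This holds for $\gamma\in K_j$, hence for all $\gamma\in\Lambda_0$.

The unitary parts of two such representatives of the same element of $\cR$ differ by $o(1)$ on a subspace of codimension $o(n)$, so they agree in $\cU$. Thus $\pi(\gamma)=[u_\gamma]$ is a homomorphism which kills $\ker\rho$.

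Finally, let $\rho(\gamma)$ be an involution conjugate to its negative. The ranks of $\rho(\gamma)+1$ and $\rho(\gamma)-1$ agree up to $o(n)$, and their sum is at most $n+o(n)$. So $u_\gamma=-1+o(1)$ on a subspace of dimension at least $n/2-o(n)$, and $\pi(\gamma)\ne1$.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{THM:main}
From a Turing machine $M$ one can compute a stable graph $\G$ and an integer $\mu>0$ such that, on a very general curve with dual graph $\G$:
\begin{enumerate}[(a)]
\item if $M$ halts, there is a stable vector bundle $E$ of slope $\mu$ with $h^0(E)=3\rk E$;
\item if $M$ does not halt, there is $\varepsilon>0$ such that $h^0(E)\le(3-\varepsilon)\rk E$ for all semistable vector bundles $E$ of slope at most $\mu+\varepsilon$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\Gamma$ be as in Theorem \ref{THM:LIN}. The image of $\Lambda_0$ in $\GL_3(R)$ contains $\mathrm{SL}_3(\F)$, and hence all $e_{ij}(W)$. If $x\in W$ and $x^2=1$, the matrix $\sigma(x)=e_{12}(x)e_{21}(-x)e_{12}(x)$ satisfies $\sigma(x)\sigma(1)^{-1}=\diag(x,x,1)$. So we have explicit words $\omega_m\in\Lambda_0$ mapping to $\diag(x_m,x_m,1)$.

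Let $\Lambda$ be the quotient of $\Lambda_0$ by the relators of $\Gamma$ evaluated at the $\omega_m$. Then $x_m\mapsto\omega_m$ defines a homomorphism $\Gamma\to\Lambda$. Let $A$ be obtained from $\C[\Lambda]$ by adjoining an invertible element $y$ with
$$y\,\omega_1=-\omega_1\,y.$$
The algebra $A$ has a computable elementary presentation. Let $\G$ and $\mu$ be associated to it as in Section \ref{SEC:curve}.

Assume that $M$ halts, and let $\bar\Gamma$ be a finite quotient of $\Gamma$ in which $J\ne1$. The homomorphism from $\Lambda_0$ to the finite group $\GL_3(\F[\bar\Gamma])$ factors through $\Lambda$ and sends $\omega_1$ to a non-trivial involution. In the complex regular representation of this group, the two eigenspaces of $\omega_1$ have the same dimension, and we let $y$ exchange them. So $A$ has a non-zero finite-dimensional module, hence a simple one. We conclude by Theorem \ref{THM:univ}(a).

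Assume that $M$ does not halt. An asymptotic representation of $A$ would give, by Proposition \ref{PROP:unit}, a homomorphism $\Lambda\to\cU$ which does not kill $\omega_1$. Its composition with $\Gamma\to\Lambda$ would contradict Theorem \ref{THM:LIN}(b). So there is none, and we conclude by Theorem \ref{THM:univ}(c).
\end{proof}

\begin{corollary}\label{COR:main}
\hfill
\begin{enumerate}[(a)]
\item The set of triples $(\G,\mu,\lambda)$, with $\mu,\lambda\in\mathbb N$ and $\Phi_\G(\mu)<\lambda$, is not recursively enumerable.
\item No algorithm computes $\Phi_\G(\mu)$ to within $1/m$ from the input $(\G,\mu,m)$.
\item When some $\cB_C(r,\mu r,3r)$ is non-empty on a very general curve with dual graph $\G$, the least such $r$ is not bounded by any computable function of $(\G,\mu)$.
\end{enumerate}
\end{corollary}

\begin{proof}
In Theorem \ref{THM:main}, we have $\Phi_\G(\mu)<3$ if and only if $M$ does not halt. This gives (a). An algorithm as in (b) would enumerate the set in (a). A bound as in (c) would reduce the halting of $M$ to the existence of a non-zero $A$-module of bounded dimension, which is decidable by elimination theory.
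\end{proof}

Our construction uses the cycles of the dual graph in an essential way. We close with the case it leaves open.

\begin{question}
Is $\Phi_\G(\mu)$ computable when $\G$ is a tree, and in particular for very general smooth curves?
\end{question}

\end{document}
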